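\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kB}{\mathcal B}
\newcommand{\kG}{\mathcal G}
\newcommand{\kL}{\mathcal L}
\newcommand{\kN}{\mathcal N}
\newcommand{\kP}{\mathcal P}
\newcommand{\kR}{\mathcal R}
\newcommand{\hS}{\widehat S}
\newcommand{\oS}{\overline S}
\newcommand{\hD}{\widehat D}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\var}{Var}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1.}}

\begin{document}
\title{\bf Fluctuations in Shannon's Theorem\\ for Lamplighter Random Walks}
\author{Claude}
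\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the information $-\log\mu^n(X_n)$ of a finitely supported irreducible random walk on a wreath product. We prove that it satisfies a Central Limit Theorem whenever the projection of the walk on the base is transient. The variance is linear in $n$, unless the base is virtually $\Z^3$ and the projection has zero speed. In that case the entropy equals $nh+(c+o(1))\sqrt n$ with $c>0$, and the variance is asymptotic to $\frac\pi4c^2\,n\log n$. The results also apply to free solvable groups.
\end{abstract}

\section{Introduction}
Let $X_n=g_1\cdots g_n$ be a random walk on a group, with independent steps of finitely supported law $\mu$, and let $\mu^n$ be the law of $X_n$. This paper is about the \emph{information} of the walk and its mean, the entropy:
\[
I_n=-\log\mu^n(X_n),\qquad H_n=\E[I_n].
\]
Their first order behavior is given by Shannon's theorem for groups \cite{De,KV}.

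\begin{theorem}[Derriennic, Kaimanovich--Vershik]\label{th-KV}
The limit $h=\lim H_n/n$ exists, and $I_n/n\to h$ almost surely and in $L^1$. Moreover, $h=0$ if and only if all bounded $\mu$-harmonic functions on the group generated by $\supp\mu$ are constant.
\end{theorem}

We determine the fluctuations in this theorem for lamplighter walks, the basic examples of walks with positive entropy on amenable groups. An element of the wreath product $A\wr B$ is a pair $(\varphi,b)$, where $\varphi:B\to A$ is a finitely supported configuration of lamps and $b\in B$. The product is $(\varphi,b)(\varphi',b')=(\varphi\cdot b\varphi',bb')$, with $(b\varphi')(y)=\varphi'(b^{-1}y)$. We write $X_n=(\Phi_n,S_n)$, and assume throughout:
\begin{itemize}
\item[(H)] $\mu$ has finite support. The semigroup $\Gamma$ generated by $\supp\mu$ is a subgroup of $A\wr B$, and its projection on $B$ is onto and not injective. The walk $(S_n)$ is transient.
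\end{itemize}
The main example is $\Gamma=A\wr B$ with $A$ nontrivial. We call the walk \emph{critical} if $\Z^3$ is a subgroup of finite index of $B$ and $(S_n)$ has zero speed.

Much is known about the entropy of these walks. The difference $H_n-nh$ is the conditional entropy of $X_n$ given the Poisson boundary. Over $\Z^d$, this boundary is the final lamp configuration, as shown by Erschler \cite{E2} for $d\ge5$ and by Lyons and Peres \cite{LP} for $d\ge3$; see Frisch and Silva \cite{FS} for more general walks. Silva \cite{Si} proved continuity of $h$ in $\mu$. These works recover the past of the walk from its lamps up to an entropy $o(n)$, whereas fluctuations require control at the scale $\sqrt n$. Central Limit Theorems are known for distances in the presence of hyperbolicity: for the Green metric on hyperbolic groups \cite{Bj}, and for word metrics on acylindrically hyperbolic groups \cite{MS} and on lamplighter groups over them \cite{CGS}. The variance of $I_n$, or varentropy, enters the study of cutoff \cite{Sa}, and is bounded in \cite{HHPS} for conjugacy-invariant walks. To our knowledge, neither its order nor a limit law for $I_n$ was known for simple random walk on $(\Z/2\Z)\wr\Z^d$, for any $d\ge3$.

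The difficulty is that $\mu^n(X_n)$ is a sum over all the paths which could have produced the observed lamps, so that $I_n$ is not a local functional of the path. We study it through its defect of additivity
\[
D(n,m)=I_n-\log\mu^m(X_n^{-1}X_{n+m})-I_{n+m}.
\]
A counting argument shows that the information splits over well separated parts of the path, at a logarithmic cost for each step near the places where we cut. Outside the critical case few cuts are needed.

\begin{proposition}\label{prop-noncrit}
If the walk is not critical, then for any $\varepsilon>0$ there is $C$ such that $\|D(n,m)\|_2\le C(n+m)^\varepsilon$ for all $n,m\ge1$.
\end{proposition}

In the critical case the defect is of order $\sqrt n$, and we have to identify it. Let $0=\tau_0<\tau_1<\cdots$ be the times when $S$ is in the subgroup $\Z^3$, and let $\hS_t=S_{\tau_t}$. If $B=\Z^3$, then $\tau_t=t$. Define
\[
R_t=|\{\hS_1,\dots,\hS_t\}|,\qquad Z(s,t)=|\{\hS_1,\dots,\hS_s\}\cap\{\hS_{s+1},\dots,\hS_{s+t}\}|,
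\]
so that $Z$ is the defect of additivity of the range $R_t$. Set $\hD(s,t)=D(\tau_s,\tau_{s+t}-\tau_s)$. Our main estimate says that the two defects are proportional.

\begin{proposition}\label{prop-crit}
If the walk is critical, there are $\kappa\in\mathbb R$ and $\eta,C>0$ such that for all $s,t\ge1$,
\[
\|\hD(s,t)-\kappa Z(s,t)\|_2\le C(s+t)^{1/2-\eta}.
\]
\end{proposition}

The proof has a geometric part. Given three strands of a walk of length $n$, one can delete $n^{1/2-\delta}$ steps so that no connected piece of what remains meets all three. This reduces the defect to a sum of interactions between pairs of blocks, which we then average with martingales. The next result ensures that the limits are not degenerate.

\begin{proposition}\label{prop-lower}
We have $h>0$, and $(I_n-nh)/\sqrt n$ does not tend to $0$ in probability. If the walk is critical, then $\limsup_n(2H_n-H_{2n})/\sqrt n>0$.
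\end{proposition}

These three propositions lead to our main result.

\begin{theorem}\label{th-main}
Assume {\rm(H)}.
\begin{itemize}
\item[(i)] If the walk is not critical, then $H_n=nh+O(n^\varepsilon)$ for every $\varepsilon>0$, and there is $\sigma>0$ such that
\[
\var(I_n)\sim\sigma^2n\qquad\text{and}\qquad\frac{I_n-nh}{\sqrt n}\Longrightarrow\kN(0,\sigma^2).
\]
\item[(ii)] If the walk is critical, there is $c_*>0$ such that $H_n=nh+(c_*+o(1))\sqrt n$,
\[
\var(I_n)\sim\frac\pi4\,c_*^2\,n\log n\qquad\text{and}\qquad\frac{I_n-nh}{\sqrt{n\log n}}\Longrightarrow\kN\Big(0,\frac\pi4c_*^2\Big).
\]
\end{itemize}
\end{theorem}

\begin{remark}
In case (ii), the ratio $\var(I_n)/\big((H_n-nh)^2\log n\big)$ tends to $\pi/4$, whatever the lamp group and the measure. The proof shows that $I_n-nh$ differs from a positive multiple of a centered range by $O(\sqrt n)$ in $L^2$.
\end{remark}

\begin{remark}
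The Magnus embedding realizes the free solvable group of rank $r\ge2$ and derived length $k\ge2$ as a subgroup of $\Z^r\wr B$, where $B$ is free solvable of derived length $k-1$. Thus Theorem~\ref{th-main} covers all finitely supported irreducible walks on these groups, apart from centered walks with $(r,k)=(2,2)$, whose projection is recurrent. The critical walks are the centered ones with $(r,k)=(3,2)$.
\end{remark}

Section~\ref{sec-not} collects notation and known estimates. In Section~\ref{sec-cluster} we decompose the information and prove Proposition~\ref{prop-noncrit}. Propositions~\ref{prop-crit} and~\ref{prop-lower} are proved in Sections~\ref{sec-range} and~\ref{sec-lower}, and Theorem~\ref{th-main} in Section~\ref{sec-clt}. The Appendix contains a lower bound on the length of paths inside the trace of a critical walk.

\section{Notation and Prerequisites}\label{sec-not}
We fix a left-invariant word metric $d$ on $B$, write $|x|=d(e,x)$, and let $V(r)$ be the volume of a ball of radius $r$. If $g_i=(\varphi_i,b_i)$, the $i$-th step multiplies the lamps on the right by $\psi_i=S_{i-1}\varphi_i$. We say that it \emph{touches} the sites of $\supp\psi_i$. Fix $R\ge1$ such that $S_{i-1}$ and these sites are always within distance $R$ of $S_i$.

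Intervals are intervals of integers, and the constants $c,C$ depend only on $\mu$. We work up to a large time $N$. An event holds \emph{with high probability} (w.h.p.) if its complement has probability $O(N^{-10})$, and $a\lesssim b$ means $a\le(\log N)^Cb$. Since $0\le I_n\le Cn$, the exceptional events contribute $O(1)$ to our $L^2$ estimates.

\paragraph{Slots.}
By (H), $\Gamma$ contains an element $z_0\ne e$ with trivial projection, and $B$ is infinite. Choose $g\in\Gamma$ such that $z_0$ and $gz_0g^{-1}$ have disjoint supports. Expanding $z_0z_0^{-1}gg^{-1}$ and $z_0gz_0^{-1}g^{-1}$, we get two words $u_0,u_1$ over $\supp\mu$. They have the same length $L$ and the same probability, and their products are $e$ and $z=(\zeta,e)\ne e$.

Cut a time interval into \emph{windows} of $L$ steps. A window is a \emph{slot} if its steps spell $u_0$ or $u_1$, and its \emph{bit} says which. The net effect of a slot starting at $x$ is to multiply the lamps by $(x\zeta)^{\rm bit}$. Given everything but the bits, the bits are independent and uniform, and the positions at the ends of the windows are known. This way of conditioning goes back to Erschler \cite{E1}.

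\paragraph{The walk on the base.}
Let $p_t$ be the law of $S_t$. Varopoulos' bounds \cite[Chapter VII]{VSC} give
\begin{equation}\label{varo}
\sup_xp_t(x)\le\begin{cases}Ct^{-2}&\text{if }V(r)\ge cr^4\text{ for all }r,\\ C\exp(-ct^{1/3})&\text{if $B$ has exponential growth.}\end{cases}
\end{equation}
These bounds and \eqref{kernel} below are usually stated when the support contains $e$ and a symmetric generating set. One applies them to $p_t$, for a large multiple $t$ of the period, on the subgroup of finite index generated by its support.

If $\liminf V(r)/r^4=0$, then by Gromov's theorem in the form of \cite{DW}, $B$ has a subgroup $\Z^d$ of finite index, with $d\le3$. Define $\tau_t$ and $\hS_t$ with respect to this subgroup. The \emph{excursions} $(g_i)_{\tau_{t-1}<i\le\tau_t}$ are i.i.d., and their length has an exponential moment. So $\hS$ is an irreducible walk on $\Z^d$ with an exponential moment. If its mean is nonzero, we say that there is a \emph{drift}. Otherwise transience forces $d=3$, and the walk is critical.

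\paragraph{The critical case.}
Assume until the end of this section that the walk is critical. By Alexopoulos' estimates for centered walks \cite{Al},
\begin{equation}\label{kernel}
\sup_xp_t(x)\le Ct^{-3/2},\qquad p_t(e)\ge ct^{-3/2}\ \text{ for large multiples $t$ of the period.}
\end{equation}
Write the elements of $B$ as $xf$, with $x\in\Z^3$ and $f$ in a fixed set of coset representatives containing $e$. The map $xf\mapsto x$ is a quasi-isometry, and we denote by $\oS_i$ the image of $S_i$. Let $\|\cdot\|$ be the Euclidean norm and $\kB(x,\rho)$ the Euclidean ball.

Green's function $G=\sum_tp_t$ coincides on $\Z^3$ with that of $\hS$. By \cite[P26.1]{Sp} and irreducibility, $G(x)$ is of order $1/(1+|x|)$ on $B$. Comparing the mean times spent in a ball from inside and from outside, we get for $\rho\ge1$ and any starting point,
\begin{equation}\label{hit}
\pp\big(\oS\text{ visits }\kB(x,\rho)\big)\le\frac{C\rho}{\rho+\|\oS_0-x\|}.
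\end{equation}
Let $\hat p_t$ be the law of $\hS_t$, and $\Lambda$ the lattice of points which $\hS$ can reach at multiples of its period. For such multiples $t$ and $x,y\in\Lambda$, we have \cite[Chapter 2]{LL}
\begin{equation}\label{grad}
\hat p_t(x)\le Ct^{-3/2},\qquad|\hat p_t(x)-\hat p_t(y)|\le C\|x-y\|\,t^{-2}.
\end{equation}
Let $\gamma$ be the escape probability of $\hS$, let $\Sigma$ be its covariance matrix, and put $a=4\gamma^2(2\pi)^{-3/2}(\det\Sigma)^{-1/2}$. Then
\begin{equation}\label{JP}
\E[R_t]=\gamma t+(a+o(1))\sqrt t,\qquad\var(R_t)\sim\frac{\gamma^4\,t\log t}{2\pi^2\det\Sigma}=\frac\pi4a^2\,t\log t,
\end{equation}
and $R_t$ satisfies a Central Limit Theorem. The variance and the limit law are due to Jain and Pruitt \cite{JP}; see also \cite[Section 5.5]{C}. For the mean, let $T_0$ be the return time of $\hS$ to $0$. Then $\E[R_t]-\gamma t=\sum_{j<t}\pp(j<T_0<\infty)$. The summands have generating function $(U(y)^{-1}-U(1)^{-1})/(1-y)$, where $U(y)=\sum_j\hat p_j(0)y^j$, and one concludes with the local limit theorem and Karamata's theorem.

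We also use Khas'minskii's lemma in the following form.

\begin{lemma}\label{lem-khas}
Let $(\xi_t)_{t\ge1}$ be adapted to $(\mathcal F_t)_{t\ge0}$, with $0\le\xi_t\le b$ and $\E[\sum_{s>t}\xi_s\mid\mathcal F_t]\le b$ for all $t$. Then $\pp(\sum_t\xi_t>3bk)\le2^{-k}$ for all integers $k\ge1$.
\end{lemma}
\begin{proof}
After any stopping time, the sum gains more than $2b$ with conditional probability at most $1/2$. When it first does so, it has gained at most $3b$. Iterate $k$ times.
\end{proof}

W.h.p., the first $N$ excursions have length $\lesssim1$, and for all $x$, all $i,j,s\le N$ and all $1\le m\le N$,
\begin{align}
\|\oS_i-\oS_j\|&\lesssim\sqrt{|i-j|},\label{modulus}\\
|\{t\le N:\oS_t\in\kB(x,\rho)\}|&\lesssim\rho^2&&\text{for }\rho\ge1,\label{occ}\\
|\{t\le N:t\equiv s\!\!\pmod m,\ \hS_t\in\kB(x,\rho)\}|&\lesssim\rho^2/m&&\text{for }\rho\ge\sqrt m.\label{occm}
\end{align}
The first bound comes from Bernstein's inequality. The other two come from Lemma~\ref{lem-khas}, the bounds on $G$ and $\hat p_t$, and a union bound over polynomially many balls and progressions.

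\section{Cluster Decomposition}\label{sec-cluster}
In this section we only assume (H).

\subsection{Information of a set of times}
A \emph{path} is a sequence $(g_1,\dots,g_N)$ of elements of $\supp\mu$. For $T\subset[1,N]$, let $S(T)=\{S_i:i\in T\}$, let $\partial T=\{i\in T:i+1\notin T\}$, and let $\Phi_T$ be the product of the $\psi_i$, $i\in T$, in chronological order. Set
\[
O_T=\big((S_i)_{i\in\partial T},\ \Phi_T\big).
\]
A \emph{replacement} in $T$ substitutes steps $(g'_i)_{i\in T}$ for $(g_i)_{i\in T}$, and has weight $\prod_{i\in T}\mu(g'_i)$. If it preserves $O_T$, then it changes neither $S_i$ nor $\psi_i$ for $i\notin T$. We define $F(T)$ by letting $e^{-F(T)}$ be the total weight of the replacements in $T$ which preserve $O_T$. In other words, $e^{-F(T)}$ is the probability of the observed value of $O_T$, given the steps outside $T$. In particular,
\[
F\big((n,n+m]\big)=-\log\mu^m(X_n^{-1}X_{n+m}).
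\]
We first check that the lit lamps follow the path closely.

\begin{lemma}\label{lem-anchor}
There is $C_0$ such that, with $\ell=C_0\log N$, the following holds w.h.p. For every union $T$ of at most two intervals and every $i\in T$, some site of $\supp\Phi_T\cup S(\partial T)$ lies within distance $\ell$ of $S_i$.
\end{lemma}
We call such a site an \emph{anchor} of $i$, and we take $N$ so large that $\ell\ge R$.

\begin{proof}
Fix $T$ and $i$, and let $j$ be the first element of $\partial T$ with $j\ge i$. Cut the times after $i$ into windows. Let $b=LR+2\max\{|y|:y\in\supp\zeta\}$. For $1\le k\le\ell/(4b)$, let $\sigma_k$ be the first end of a window at which $d(S_i,S_{\sigma_k})\ge2kb$. These stopping times are finite and distinct. Hence, except with probability $e^{-c\ell}$, at least $c\ell$ of the windows starting at these times are slots. Call these slots selected.

If $d(S_i,S_j)\le\ell$, then $S_j$ is an anchor. Otherwise all selected slots lie in $(i,j]$. Condition on everything but their bits, and fix $y_0\in\supp\zeta$. The sets $S_{\sigma_k}\supp\zeta$ are disjoint and within distance $\ell$ of $S_i$. For a selected slot, $\Phi_T(S_{\sigma_k}y_0)$ has the form $\alpha\,\zeta(y_0)^{\rm bit}\beta$, where $\alpha,\beta\in A$ are known. These values are independent, and each is trivial with probability at most $1/2$. So $i$ has no anchor with probability at most $2e^{-c\ell}$. There are at most $N^5$ pairs $(T,i)$, and we take $C_0$ large.
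\end{proof}

\subsection{The decomposition}
Two times $i,j\in[1,N]$ are \emph{in contact} if $d(S_i,S_j)\le6\ell$. The \emph{clusters} of a set of times are the connected components of the graph which this relation induces on it. For $M\subset[1,N]$, let $M^+\supset M$ be the set of times in contact with some element of $M$.

Let $K\subset B$ be finite and $Q\subset[1,N]$. A time $i\in Q$ is \emph{exposed} if $d(S_i,K)\le2R$ or $d(S_i,\supp\Phi_Q)>\ell$. The \emph{record} of $Q$ consists of $O_Q$ and of the list of the triples $(i,S_i,g_i)$ for exposed $i$. We let $e^{-f(Q,K)}$ be the total weight of the replacements in $Q$ which preserve the record, $K$ being kept fixed.

\begin{proposition}\label{prop-cut}
W.h.p., for every union $T$ of at most two intervals, and every $M$ with $\partial T\subset M\subset[1,N]$,
\begin{equation}\label{cut}
\Big|F(T)-\sum_{Q\text{ cluster of }T\setminus M}f\big(Q,S(M)\big)\Big|\le C|M^+|\log N.
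\end{equation}
\end{proposition}
Two features matter later: $M$ may depend on the path, and $f$ does not depend on $T$.

\begin{proof}
Fix $T\neq\emptyset$, the steps outside $T$, and the value of $O_T$. Let $\Omega$ be the set of paths with these data. Consider a path of $\Omega$ in which every $i\in T$ has an anchor, and a set $M\supset\partial T$. Put $K=S(M)$. Let $E$ be the set of paths which have the same steps as this one outside $T\setminus M$, and the same record on each of its clusters $Q$.

\step1 We compute the probability of $E$ and show that $E\subset\Omega$. A replacement which preserves the record of $Q$ affects no $S_i$ or $\psi_i$ with $i\notin Q$. So $E$ is obtained by making such a replacement in each cluster, independently, and
\begin{equation}\label{prodE}
\pp\big(E\mid(g_i)_{i\notin T}\big)=\prod_{i\in M\cap T}\mu(g_i)\ \prod_Qe^{-f(Q,K)}.
\end{equation}
After the replacement, a time of $Q$ is either exposed, and has not moved, or is located within distance $\ell$ of $\supp\Phi_Q$. So it only touches sites within distance $\ell+2R$ of the original set $S(Q)$. These regions are disjoint for distinct clusters.

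A site at distance more than $R$ from $K$ is not touched by $M$ and lies in at most one region. The value of $\Phi_T$ there is trivial or is read from a single $\Phi_Q$, and so it is unchanged. A site within distance $R$ of $K$ is touched, among the times of $T$, only by times of $M$ and by exposed times. Its value is unchanged as well. Since $\partial T\subset M$, we get $E\subset\Omega$.

\step2 We show that at most $N^{Cs}$ sets $E$ arise from pairs (path, $M$) with $|M^+|=s$. Let $\kL$ be the set of sites of $\supp\Phi_T$ at distance more than $R$ from $K$. Each site of $\kL$ is touched by exactly one cluster, its \emph{owner}. Join two sites of $\kL$ if they are at distance at most $4\ell$. The owner is constant on each connected component.

There are at most $s$ components. Indeed, let $y\in\kL$ be touched at time $i\in T$, and let $j\ge i$ be the first time in $M^+$. Then $[i,j]\subset T$. The anchors of the times in $[i,j)$ belong to $\kL$, and together with $y$ they form a chain of joined sites. Hence the component of $y$ comes within distance $2\ell$ of $S_j$. For a given $j\in M^+$, at most one component does so.

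Now specify the following data.
\begin{itemize}
\item[(a)] The sets $M$ and $M^+$, and $(S_i,g_i)$ for $i\in M^+$.
\item[(b)] The grouping into clusters of the maximal intervals of $T\setminus M$.
\item[(c)] The owner of each component of $\kL$.
\end{itemize}
For $i\notin T$, the position $S_i$ is constant on $\Omega$. For $i\in T$ it is within distance $\ell$ of an anchor, which leaves at most $CN\,V(\ell)\le N^C$ choices. There are at most $s$ intervals in (b), since each is followed by a time of $M$. So the data take at most $N^{Cs}$ values.

The data determine the records, and hence $E$. Within distance $R$ of $K$, the configuration $\Phi_Q$ is computed from (a) and (b). Elsewhere it equals $\Phi_T$ on the sites owned by $Q$, and is trivial on the others. We have $\partial Q\subset M^+$. Finally, a time of $Q\setminus M^+$ has an anchor in $\kL$ owned by $Q$, so it is not exposed.

\step3 Call one of the sets counted in Step 2 light if $\pp(E\mid\Omega)<N^{-(C+20)s}$. The union of all light sets has conditional probability at most $\sum_{s\ge1}N^{-20s}$. A path belongs to every set $E$ that it generates. So if it lies outside this union, then for every $M$,
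\[
N^{-(C+20)|M^+|}\le\pp(E\mid\Omega)=e^{F(T)}\,\pp\big(E\mid(g_i)_{i\notin T}\big)\le1.
\]
With \eqref{prodE}, this gives \eqref{cut}. We conclude by Lemma~\ref{lem-anchor} and a union bound over $T$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-noncrit}}
Take $N=n+m$. Let $M$ consist of $n$, $N$, and the times $j>n$ in contact with $[1,n]$. The clusters of $[1,N]\setminus M$ are those of $[1,n]\setminus M$ and those of $(n,N]\setminus M$. By Proposition~\ref{prop-cut}, w.h.p.
\[
|D(n,m)|\le C|M^+|\log N\le C(2\nu_n+\nu_N)\log N,
\]
where $\nu_k$ is the number of pairs $1\le i\le k\le j\le N$ with $d(S_i,S_j)\le12\ell$. It remains to see that $\|\nu_k\|_2\le N^{o(1)}$, uniformly in $k$.

If $B$ has exponential growth, then by \eqref{varo} and $V(12\ell)\le N^C$, w.h.p.\ all these pairs satisfy $j-i\lesssim1$. If there is a drift, the same holds by Cram\'er's bound for $\hS$. In both cases $\nu_k\lesssim1$ w.h.p.

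In the remaining case $cr^4\le V(r)\le e^{o(r)}$, and we use the moment bound for intersections, as in \cite[Section 5]{AS}. Let $l^-$ and $l^+$ be the local times of the independent walks $(S_k^{-1}S_{k-t})$ and $(S_k^{-1}S_{k+t})$, and let $G_N=\sum_{t\le N}p_t$. We have
\[
\E[l^+(x)l^+(x')]\le G_N(x)G_N(x^{-1}x')+G_N(x')G_N(x'^{-1}x),
\]
and likewise for $l^-$ with the reflected kernel. By Cauchy--Schwarz and \eqref{varo}, for any $y\in B$,
\[
\Big\|\sum_xl^-(x)l^+(xy)\Big\|_2\le2\sum_xG_N(x)^2\le2\sum_{s,t\le N}\sup_xp_{s\vee t}(x)\le C\log N.
\]
Summing over $|y|\le12\ell$ gives $\|\nu_k\|_2\le CV(12\ell)\log N=N^{o(1)}$.\hfill$\square$

\section{Comparison with the Range}\label{sec-range}
In this section the walk is critical, and we prove Proposition~\ref{prop-crit}. By \eqref{occ}, w.h.p.\ $|M^+|\lesssim|M|$ for all $M$, so the error in \eqref{cut} is $\lesssim|M|$. The functional
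\[
\kR(T)=|S(T)\cap\Z^3|
\]
also satisfies \eqref{cut}, with $f(Q,K)=\kR(Q)$. For disjoint intervals, put
\[
D_F(J,J')=F(J)+F(J')-F(J\cup J'),
\]
and define $D_\kR$ in the same way. For $J=(0,\tau_s]$ and $J'=(\tau_s,\tau_{s+t}]$, these two quantities are $\hD(s,t)$ and $Z(s,t)$.

\subsection{Counting intersections}
For an integer $\rho\le N$, say that a point of $\rho\Z^3$ is \emph{near} an interval $J$ if it is within distance $10\rho$ of $\oS(J)$.

\begin{lemma}\label{lem-box}
W.h.p., for any $k\le3$ disjoint intervals of $[1,N]$ and any $r\ge\rho$, every ball of radius $r$ contains $\lesssim(r/\rho)^{3-k}$ points of $\rho\Z^3$ which are near all these intervals.
\end{lemma}
\begin{proof}
The case $k=0$ is clear. Let $k\ge1$, and condition on the steps before the last interval. Let $\kP$ be the set of points of the ball which are near the first $k-1$ intervals. By induction we may assume that any ball of radius $r'\ge\rho$ contains $\lesssim(r'/\rho)^{4-k}$ points of $\kP$. Since $4-k\ge1$, a sum over dyadic shells gives
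\[
\sup_y\sum_{x\in\kP}\frac{\rho}{\rho+\|x-y\|}\lesssim(r/\rho)^{3-k}.
\]
By \eqref{hit}, this bounds the expected number of points of $\kP$ that the walk will approach within $10\rho$, from any position. Each step approaches a bounded number of them. We apply Lemma~\ref{lem-khas}, and a union bound over polynomially many intervals, scales and balls.
\end{proof}

Let $\nu(J,J')$ be the number of pairs of $J\times J'$ in contact. Apply \eqref{cut} with $M$ made of the right ends of $J,J'$ and of the times of $J'$ in contact with $J$. Then use Lemma~\ref{lem-box} with $k=2$ and $\rho=\lceil\log^2N\rceil$, together with \eqref{modulus} and \eqref{occ}. We find that w.h.p., for all disjoint intervals,
\begin{equation}\label{apriori}
|D_F(J,J')|+|D_\kR(J,J')|\lesssim1+\nu(J,J'),\qquad\nu(J,J')\lesssim\sqrt{|J|\wedge|J'|}.
\end{equation}

\subsection{Separating three strands}
A \emph{chain} is a sequence of times, each in contact with the next. The following lemma is proved in the Appendix.

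\begin{lemma}\label{lem-tort}
There is $\delta\in(0,1/4)$ such that w.h.p., for all $\rho\ge N^{1/10}$, every chain from $i$ to $j$ with $\|\oS_i-\oS_j\|\ge\rho$ has at least $\rho^{1+2\delta}$ links.
\end{lemma}

\begin{proposition}\label{prop-sep}
W.h.p., for any three disjoint intervals of $[1,N]$, there is a set $M$ with $|M|\lesssim N^{1/2-\delta}$ such that no cluster of $[1,N]\setminus M$ meets all three.
\end{proposition}
\begin{proof}
Let $\rho\ge\rho_0=\lceil N^{1/10}\rceil$ and $x\in\Z^3$. Consider the contact graph on the times located in $\kB(x,3\rho)$. It has $\lesssim\rho^2$ vertices by \eqref{occ}. Sort them into levels, according to their graph distance from the times located in $\kB(x,\rho)$. By Lemma~\ref{lem-tort}, a chain which starts in $\kB(x,\rho)$ and leaves $\kB(x,2\rho)$ meets each of the first $\lfloor\rho^{1+2\delta}\rfloor$ levels. The smallest of these levels, say $M(x,\rho)$, has $\lesssim\rho^{1-2\delta}$ elements.

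Let $\rho$ run over the values $2^j\rho_0$, $j\ge0$, up to the diameter of the trace, which is $\lesssim\sqrt N$. Let $\kP_\rho$ be the set of points of $\rho\Z^3$ near all three intervals. By Lemma~\ref{lem-box}, $|\kP_\rho|\lesssim1$. Let $M$ be the union of the sets $M(x,\rho)$ for $x\in\kP_\rho$, and of the times located within distance $\rho_0$ of $\kP_{\rho_0}$. Then $|M|\lesssim N^{1/2-\delta}+N^{1/5}$.

Take $i\notin M$, and let $b$ be the largest of the distances from $\oS_i$ to the traces of the three intervals. If $b<8\rho_0$, the point of $\rho_0\Z^3$ closest to $\oS_i$ is in $\kP_{\rho_0}$, which contradicts $i\notin M$. So $4\rho\le b<8\rho$ for one of our scales. The point $x\in\rho\Z^3$ closest to $\oS_i$ belongs to $\kP_\rho$. Therefore the cluster of $i$ is located in $\kB(x,2\rho)\subset\kB(\oS_i,3\rho)$, and it misses one of the intervals.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-crit}}
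Let $n$ be large and $s+t\le n$. Take $N=\lceil2n\E[\tau_1]\rceil$, so that $\tau_n\le N$ w.h.p. Let $m$ be a multiple of the period of $\hS$ closest to $n^{1-\delta/10}$, and set
\[
k=n/m,\qquad\lambda=\lceil k^{1/4}\rceil.
\]
The proof has four steps. We reduce each defect to a sum over pairs of blocks, choose a combination of the two defects whose pair interaction has total mean zero, show that this combination is small, and finally remove its dependence on $n$. All bounds are uniform in $s,t$.

\step1 Starting from $\tau_s$ in both directions, cut the past $(0,\tau_s]$ and the future $(\tau_s,\tau_{s+t}]$ into blocks of $m$ excursions. The two extreme blocks may be shorter. Let $M$ contain the right ends of all blocks, and the set given by Proposition~\ref{prop-sep} for each triple of blocks. Then $|M|\lesssim k^3n^{1/2-\delta}$.

For a set of times $T$, let $W(T)$ be the sum in \eqref{cut}. We have $W(T)=\sum_QW(T\cap Q)$, where $Q$ runs over the clusters of $[1,N]\setminus M$. We claim that
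\[
W(\text{past})+W(\text{future})-W(\text{past}\cup\text{future})=\sum_{J,J'}\big(W(J)+W(J')-W(J\cup J')\big),
\]
where $J$ runs over past blocks and $J'$ over future blocks. Indeed, each $Q$ meets at most two blocks. If it meets a past block $J$ and a future block $J'$, it contributes $W(J\cap Q)+W(J'\cap Q)-W((J\cup J')\cap Q)$ to both sides. Otherwise it contributes nothing. By Proposition~\ref{prop-cut}, w.h.p.
\begin{equation}\label{pairs}
\Big|\hD(s,t)-\sum_{J,J'}D_F(J,J')\Big|+\Big|Z(s,t)-\sum_{J,J'}D_\kR(J,J')\Big|\lesssim k^5n^{1/2-\delta}\lesssim n^{1/2-\delta/2}.
\end{equation}

\step2 Number the full blocks from $\tau_s$ outwards: $J_0,J_1,\dots$ in the past, and $J'_0,J'_1,\dots$ in the future. By \eqref{apriori}, the terms of \eqref{pairs} which involve a given block add up to $\lesssim k+\sqrt m\lesssim\sqrt m$. We discard the short blocks and the blocks $J'_j$ with $j<\lambda$, at a cost $\lesssim\lambda\sqrt m$. From now on, sums over $i,j$ are over the remaining blocks.

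Let $w_i$ and $w'_j$ be the words spelled by the blocks. They are i.i.d. Let $x_{ij}=\hS_{s+jm}-\hS_{s-im}\in\Lambda$ be the displacement from the end of $J_i$ to the start of $J'_j$. It is a function of $w_0,\dots,w_{i-1}$ and $w'_0,\dots,w'_{j-1}$. By translation invariance,
\[
D_F(J_i,J'_j)=\Delta_F(w_i,w'_j,x_{ij}).
\]
Here the deterministic function $\Delta_F(w,w',x)$ is defined for every $x\in\Z^3$, by starting $w'$ at displacement $x$ from the end of $w$ and summing the weights of replacements. Define $\Delta_\kR$ similarly.

Let $r=\sqrt m(\log N)^{C_1}$, with $C_1\ge1$ large. By \eqref{modulus} and \eqref{apriori}, w.h.p.\ all our terms are bounded by $r$, and those with $\|x_{ij}\|>r$ are $\lesssim1$. We redefine each of $\Delta_F,\Delta_\kR$ to be zero when its absolute value exceeds $r$, or when $\|x\|>r$. W.h.p.\ this changes the sums by $\lesssim k^2$. Now choose a unit vector $(\alpha,\beta)$, depending only on $n$, such that $\xi=\alpha\Delta_F+\beta\Delta_\kR$ satisfies
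\begin{equation}\label{neutral}
\sum_{x\in\Lambda}\xi_2(x)=0,\qquad\text{where}\quad\xi_1(w',x)=\E[\xi(w_0,w',x)],\quad\xi_2(x)=\E[\xi_1(w'_0,x)].
\end{equation}

\step3 We show that
\begin{equation}\label{small}
\Big\|\sum_{i,j}\xi(w_i,w'_j,x_{ij})\Big\|_2\lesssim\sqrt n\,k^{-1/8}.
\end{equation}
Let $\chi_{ij}$ be the indicator of $\{\|x_{ij}\|\le r\}$. By \eqref{grad}, $\E[\chi_{ij}]\lesssim(i+j)^{-3/2}$. By \eqref{occm}, w.h.p.\ each row and each column of $\chi$ has sum $\lesssim1$. Therefore
\begin{equation}\label{rows}
\E\sum_i\Big(\sum_j\chi_{ij}\Big)^2+\E\sum_j\Big(\sum_i\chi_{ij}\Big)^2\lesssim\sqrt k.
\end{equation}
Given the future words, the variables $\sum_j\big(\xi(w_i,w'_j,x_{ij})-\xi_1(w'_j,x_{ij})\big)$ are martingale differences in $i$. They are bounded by $4r\sum_j\chi_{ij}$. By \eqref{rows}, their sum has second moment $\lesssim r^2\sqrt k\lesssim nk^{-1/2}$. So we may replace $\xi$ by $\xi_1$.

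Let $\Psi_j=\sum_i\xi_1(w'_j,x_{ij})$, and let $\kG_j$ be generated by the first $s+jm$ excursions. Since $\Psi_j$ is $\kG_{j+1}$-measurable, the variables $\Psi_j-\E[\Psi_j\mid\kG_{j-\lambda}]$ are orthogonal when their indices differ by more than $\lambda$. By \eqref{rows}, their sum has second moment $\lesssim\lambda r^2\sqrt k\lesssim nk^{-1/4}$.

We are left with $\sum_j\E[\Psi_j\mid\kG_{j-\lambda}]=\sum_{i,j}\theta(x_{i,j-\lambda})$, where for $y\in\Lambda$, using \eqref{neutral},
\[
\theta(y)=\sum_{x\in\Lambda}\xi_2(x)\,\hat p_{\lambda m}(x-y)=\sum_{x\in\Lambda}\xi_2(x)\big(\hat p_{\lambda m}(x-y)-\hat p_{\lambda m}(-y)\big).
\]
The second expression and \eqref{grad} give $|\theta(y)|\le Cr^5(\lambda m)^{-2}\lesssim\sqrt m/\lambda^2$. The first one and Bernstein's inequality give $|\theta(y)|\le N^{-10}$ when $\|y\|>\rho:=\lceil2\sqrt\lambda\,r\rceil$.

If $\|x_{i,j-\lambda}\|\le\rho$, the two positions involved are within $2\rho$ of a point of $\rho\Z^3$ which is near both the past and the future. W.h.p.\ there are $\lesssim\sqrt n/\rho$ such points by Lemma~\ref{lem-box}, and each accounts for $\lesssim\lambda^2$ pairs by \eqref{occm}. So the last sum is w.h.p.
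\[
\lesssim\frac{\sqrt m}{\lambda^2}\cdot\lambda^2\cdot\frac{\sqrt n}{\rho}\lesssim\sqrt{n/\lambda},
\]
which proves \eqref{small}.

\step4 Collecting the errors, we have for some $\eta>0$ and all $s+t\le n$,
\begin{equation}\label{combo}
\|\alpha\hD(s,t)+\beta Z(s,t)\|_2\lesssim n^{1/2-2\eta}.
\end{equation}
Moreover $\|\hD(s,t)\|_2+\|Z(s,t)\|_2\lesssim\sqrt n$ by \eqref{apriori}. For $s=t=\lfloor n/2\rfloor$, \eqref{JP} gives
\begin{equation}\label{EZ}
\E[Z(s,s)]=2\E[R_s]-\E[R_{2s}]\ge c\sqrt n.
\end{equation}
Hence $|\beta|\lesssim|\alpha|+n^{-2\eta}$, which forces $1\lesssim|\alpha|$. With $\kappa_n=-\beta/\alpha$, \eqref{combo} becomes
\[
\|\hD(s,t)-\kappa_nZ(s,t)\|_2\lesssim n^{1/2-2\eta}.
\]
Apply this for $n$ and for $n'\in[n,2n]$, both at $s=t=\lfloor n/2\rfloor$. By \eqref{EZ}, $|\kappa_n-\kappa_{n'}|\lesssim n^{-2\eta}$. So $\kappa_n$ has a limit $\kappa$, with $|\kappa_n-\kappa|\lesssim n^{-2\eta}$. The proposition follows on taking $n=s+t$.\hfill$\square$

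\section{Lower Bounds}\label{sec-lower}
Here we prove Proposition~\ref{prop-lower}.

\subsection{A clock process}
By transience, $\Phi_n$ converges pointwise to some $\Phi_\infty$. If $h$ were zero, then by Theorem~\ref{th-KV}, $\Phi_\infty$ would be deterministic and invariant under $\Gamma$. But $z$ fixes no configuration. Thus $h>0$, as in \cite{KV}.

The next argument uses idle periods of the walk as a random clock. This device is used for lazy walks by Mathieu and Sisto \cite{MS}, and with short loops in place of laziness by Asselah and Schapira \cite{AS}. Since $\mu^L(e)>0$, we can write $\mu^L=(1-p)\delta_e+p\mu_1$, with $0<p<1$ and $\mu_1$ a probability measure. So $X_{Lk}$ has the law of a $\mu_1$-walk after an independent binomial$(k,p)$ number of steps. Let $n=Lk$ and $n'=L(k+\lfloor\sqrt k\rfloor)$. By the local limit theorem for the binomial law, the total variation distance between $\mu^n$ and $\mu^{n'}$ stays bounded away from $1$.

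Suppose that $(I_n-nh)/\sqrt n\to0$ in probability. Let $b=h(n'-n)/3$ and $\mathcal A=\{g:\mu^n(g)\ge e^{-nh-b}\}$. Then $\mu^n(\mathcal A)\to1$ and $|\mathcal A|\le e^{nh+b}$. On the other hand,
\[
\mu^{n'}(\mathcal A)\le\pp(I_{n'}<n'h-b)+|\mathcal A|\,e^{-n'h+b}\le o(1)+e^{-b}\to0,
\]
which is a contradiction.

\subsection{Ambiguous lamps}
Assume that the walk is critical. Since $2H_n-H_{2n}$ is the conditional entropy $H(X_n\mid X_{2n})$, we look for lamps which either half of the path could have switched.

Let $U=\supp\zeta$. Conjugate $u_0,u_1$ by an element of $\Gamma$ with projection $v$, and append to both the same long word with product $e$. We get words of some length $L'$, a multiple of the period of $S$, whose products are $e$ and a lamp configuration with support $vU$. In this subsection, windows and slots refer to these words. We can take $|v|$ as large as we like, and then make the probability $\varepsilon$ that a window is a slot as small as we like. We say that a slot at position $x$ \emph{covers} $xvU$.

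Let $n$ be a large multiple of $L'$, and cut $[1,2n]$ into windows. Two slots form a \emph{good pair} if they lie in different halves and have the same position $x$, and if between them no slot covers a site of $xvU$ and no step outside the slots touches $xvU$.

Fix two windows, one in each half, separated by $t\in[n/2,n]$ steps. They are slots with the same position with probability $\varepsilon^2p_t(e)\ge c\varepsilon^2t^{-3/2}$. By \eqref{kernel}, for any $y\in B$,
\[
\sum_{s\le t}p_s(y)p_{t-s}(y^{-1})\le Ct^{-3/2}\big(G(y)+G(y^{-1})\big)\le\frac{Ct^{-3/2}}{1+|y|}.
\]
An intermediate step can spoil the pair only if its position relative to $x$ is one of boundedly many $y$, all with $|y|\ge|v|-C$. An intermediate slot can spoil it only if its relative position is in $vUU^{-1}v^{-1}$, and it costs an extra factor $\varepsilon$. So the pair is good with probability at least
\[
\varepsilon^2t^{-3/2}\big(c-C/|v|-C\varepsilon\big),
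\]
where $c,C$ do not depend on $v$ or $L'$. Fix $v$ and $L'$ so that the last factor is positive. Summing over the windows, the expected number of good pairs is at least $c'\sqrt n$.

Goodness does not depend on the bits. Distinct good pairs cover disjoint sets, since a slot of one lies between the slots of the other. Let $\kG$ reveal all steps, except that for each good pair it reveals only the sum of the two bits. Then $\kG$ determines $X_{2n}$. Given $\kG$, the first bits of the good pairs with sum $1$ are independent and uniform, and they can be read from $X_n$. On average, half of the good pairs have sum $1$. Therefore
\[
2H_n-H_{2n}=H(X_n\mid X_{2n})\ge H(X_n\mid\kG)\ge\frac{\log2}2\,c'\sqrt n.
\]
This ends the proof of Proposition~\ref{prop-lower}.\hfill$\square$

\section{Dyadic Decomposition}\label{sec-clt}
\subsection{Almost additive functionals}
The next lemma is a form of Le Gall's dyadic argument \cite{LG}. Close versions appear in \cite{AS,MS}. We write $\overline Y=Y-\E[Y]$.

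\begin{lemma}\label{lem-add}
Let $Y_n\in L^2$ be a function of the first $n$ terms of an i.i.d.\ sequence, and let $\vartheta$ be the shift. Assume that for some $\beta\in(0,1/2)$ and all $n,m\ge1$,
\[
\|Y_n+Y_m\circ\vartheta^n-Y_{n+m}\|_2\le C(n+m)^\beta.
\]
Then there are $v\in\mathbb R$ and $\sigma\ge0$ such that $\E[Y_n]=vn+O(n^\beta)$, $\var(Y_n)/n\to\sigma^2$, and $\overline Y_n/\sqrt n\Longrightarrow\kN(0,\sigma^2)$.
\end{lemma}
\begin{proof}
Cut $[1,n]$ into blocks of length $k$ and a remainder, and let $Y_{n,k}$ be the sum of the values of $Y$ on these pieces. Merge the pieces two by two, repeatedly. The $j$-th round produces at most $n/(2^{j-1}k)$ independent defects, each of $L^2$ norm at most $C(2^jk)^\beta$. Summing over $j$,
\[
|\E[Y_n]-\E[Y_{n,k}]|\le Cn\,k^{\beta-1},\qquad\|\overline Y_n-\overline Y_{n,k}\|_2\le C\sqrt n\,k^{\beta-1/2}.
\]
Up to one term, $Y_{n,k}$ is a sum of $\lfloor n/k\rfloor$ independent copies of $Y_k$. So every limit point of $\E[Y_n]/n$ is within $Ck^{\beta-1}$ of $\E[Y_k]/k$, and every limit point of $\|\overline Y_n\|_2/\sqrt n$ is within $Ck^{\beta-1/2}$ of $\|\overline Y_k\|_2/\sqrt k$. This gives the first two claims. For the third, apply the classical Central Limit Theorem to $Y_{n,k}$, and let $k\to\infty$.
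\end{proof}

Part (i) of Theorem~\ref{th-main} follows from Proposition~\ref{prop-noncrit} and Lemma~\ref{lem-add} with $Y_n=I_n$. Here $v=h$, and $\sigma>0$ by Proposition~\ref{prop-lower}.

\subsection{Central Limit Theorem in the critical case}
We first pass from deterministic times to return times. Let $t=\lfloor n/\E[\tau_1]\rfloor$ and $N=2n$. We claim that
\begin{equation}\label{transfer}
\big\|(I_{\tau_t}-h\tau_t)-(I_n-hn)\big\|_2\lesssim n^{9/20}.
\end{equation}
Let $b=\lfloor n^{3/5}\rfloor$ and $u=\lfloor\sqrt b\rfloor$. W.h.p.\ $|\tau_t-n|\le b$. Cut $(n-b,n+b]$ into blocks of length $u$, and add them one at a time to $(0,n-b]$. By \eqref{apriori}, each addition has defect $\lesssim\sqrt u$. So w.h.p., for all $j\le2b$, the increment $I_{n-b+j}-I_{n-b}$ equals the sum of $F$ over the first $\lfloor j/u\rfloor$ blocks, up to an error $\lesssim b/\sqrt u+u$. These terms are i.i.d., bounded by $Cu$, and have mean $H_u$. Using \eqref{apriori} at every scale,
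\[
0\le H_u-uh=\sum_{j\ge0}2^{-j-1}\,\E[D(2^ju,2^ju)]\lesssim\sqrt u.
\]
Doob's inequality now shows that $\max_{j\le2b}|I_{n-b+j}-I_{n-b}-jh|$ has $L^2$ norm $\lesssim b/\sqrt u+\sqrt{bu}\lesssim b^{3/4}$. This proves \eqref{transfer}.

By Proposition~\ref{prop-crit}, Lemma~\ref{lem-add} applies to the following functional of the excursions:
\[
Y_t=I_{\tau_t}-h\tau_t-\kappa(R_t-\gamma t).
\]
By \eqref{transfer} and \eqref{JP}, $\E[Y_t]=o(t)$. Hence $\E[Y_t]=o(\sqrt t)$ and $\|Y_t\|_2=O(\sqrt t)$. Using \eqref{transfer} again,
\[
I_n-nh=\kappa(R_t-\gamma t)+\mathcal E_n,\qquad\text{with}\quad\E[\mathcal E_n]=o(\sqrt n),\quad\|\mathcal E_n\|_2=O(\sqrt n).
\]
Taking expectations and using \eqref{JP}, we get $H_n-nh=(c_*+o(1))\sqrt n$, with $c_*=\kappa a/\sqrt{\E[\tau_1]}$. Then $(2H_n-H_{2n})/\sqrt n\to(2-\sqrt2)c_*$, so $c_*>0$ by Proposition~\ref{prop-lower}. Finally, $\mathcal E_n$ is negligible in $L^2$ at the scale $\sqrt{n\log n}$. So
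\[
\var(I_n)\sim\kappa^2\var(R_t)\sim\frac\pi4c_*^2\,n\log n,
\]
and the Central Limit Theorem for $I_n$ follows from that for $R_t$. This proves part (ii).\hfill$\square$

\appendix
\section{Length of Chains}
We prove Lemma~\ref{lem-tort} by the method of Aizenman and Burchard \cite{AB}: a curve is long if it is seldom straight. Let $q$ be a large integer, to be fixed below, and set $r_j=q^{2j}\log^2N$. In this appendix $c$ and $C$ do not depend on $q$. Say that the scale $j\ge1$ is \emph{flat} at $x\in\Z^3$ if $\kB(x,3r_j)$ contains a segment of length $r_j$, all of whose points are within $3r_j/q$ of $\oS([1,N])$.

\step1 We show that for $q$ large, for all $x$ and all $k\ge1$,
\begin{equation}\label{flat}
\pp(\text{at least $k/2$ of the scales $1,\dots,k$ are flat at }x)\le q^{-400k}.
\end{equation}
A \emph{row} at scale $j$ is a family of $\lfloor q/100\rfloor$ balls of radius $4r_j/q$, whose centers are aligned, spaced by $20r_j/q$, and at distance between $r_j/5$ and $4r_j$ from $x$. If $j$ is flat, keep a piece of the segment of length $r_j/4$ at distance at least $r_j/4$ from $x$, and move its ends to the grid $(r_j/q)\Z^3$. This shows that in a deterministic list of at most $Cq^6$ rows, there is one whose balls are all visited.

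Fix $\lceil k/2\rceil$ scales and one row at each of them. We get $n_*$ disjoint balls, with $cqk\le n_*\le qk$. For distinct balls $b,b'$, let $P(b,b')$ be the largest probability of visiting $b'$ from a starting point located in $b$. By \eqref{hit}, $P(b,b')\le C/i$ if the balls are $i$ places apart in the same row. If they have scales $j\ne j'$, then $P(b,b')\le Cr_{j'}/(q\max(r_j,r_{j'}))$. Give the weight $w(b)=q^{-j}$ to a ball of scale $j$. Then
\[
\sum_{b'\ne b}P(b,b')w(b')\le Cw(b)\Big(\log q+\sum_{j'\ne j}q^{-|j-j'|}\Big)\le C(\log q)\,w(b).
\]
Let $\nu$ be the number of visited balls. Ordering balls by their first visits, the Markov property gives $\E\binom\nu u\le n_*q^k(C\log q)^u$ for $1\le u\le n_*$. Since $\binom{n_*}u\ge(n_*/u)^u$,
\[
\pp(\nu=n_*)\le n_*q^k\Big(\frac{Cu\log q}{n_*}\Big)^u\le n_*q^ke^{-u},\qquad\text{for }u=\Big\lfloor\frac{c'qk}{\log q}\Big\rfloor,
\]
with $c'$ small. There are at most $(Cq^6)^k$ choices of scales and rows, and \eqref{flat} follows for $q$ large.

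We now fix such a $q$. By a union bound, w.h.p.\ the event in \eqref{flat} fails for all $\|x\|\le CN$ and all $k$ with $q^{2k}\ge N^{1/11}$.

\step2 Take a chain whose ends are at distance at least $\rho\ge N^{1/10}$, and join its successive positions $\oS_i$ by segments. For $N$ large these segments are shorter than $r_0$, so the curve stays within $r_0$ of $\oS([1,N])$. Let $k$ be the largest integer with $r_k\le\rho$. Then $q^{2k}\ge\rho/(q^2r_0)\ge N^{1/11}$.

A \emph{$j$-arc} is a piece of the curve run until it first reaches distance $r_j$ from its starting point. A piece of the curve from $y$ to $y'$ contains $\lfloor\|y-y'\|/r_{j-1}\rfloor$ successive $(j-1)$-arcs. So a $j$-arc contains $q^2$ of them which do not overlap in time. Call it \emph{straight} if it does not contain $q^2+1$.

If a straight $j$-arc has ends $y_0,y_1$, each of its points $y$ satisfies
\[
\|y-y_0\|+\|y-y_1\|<(1+2q^{-2})r_j.
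\]
Hence the arc stays within $2r_j/q$ of the line through $y_0$ and $y_1$. Its projection on this line covers $[y_0,y_1]$, so every point of this segment is within $3r_j/q$ of $\oS([1,N])$. Thus $j$ is flat at any $x\in\Z^3$ within distance $1$ of the arc.

Starting from a $k$-arc, build a tree of nested arcs, in which a straight arc has $q^2$ children, any other arc has $q^2+1$, and the leaves are $0$-arcs. By Step 1, each leaf has at most $k/2$ straight ancestors. A uniform random descent from the root therefore reaches a given leaf with probability at most $q^{-2k}(1+q^{-2})^{-k/2}$. So there are at least $q^{2k}(1+q^{-2})^{k/2}$ leaves. They do not overlap in time and each has length at least $r_0$, so the chain has at least as many links. Since $q^{2k}\ge\rho/(q^2\log^2N)$, this number exceeds $\rho^{1+2\delta}$ for some $\delta=\delta(q)>0$ and all large $N$.\hfill$\square$

\end{document}
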